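# Universality in invariant random-matrix models: Extent of the Airy law near the soft edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many eigenvalues of an invariant one-matrix model obey the Airy law. For every $\beta>0$ and every regular one-cut analytic potential, the joint law of the $k$ extreme eigenvalues, unfolded by the limiting density, approaches that of the first $k$ points of the Airy$_\beta$ process in total variation if and only if $k=o(N)$. Under the customary linear scaling the threshold is $k\asymp N^{2/5}$, and we compute the limiting distance across it. The quartic and sextic models are special cases.

## I. Introduction

We study $N$ ordered eigenvalues $\lambda_1<\dots<\lambda_N$ with joint density

$$
p(\lambda)\propto\prod_{i<j}|\lambda_i-\lambda_j|^\beta\exp\Big\{-\frac{\beta N}2\sum_iV(\lambda_i)\Big\},\qquad \beta>0. \tag{1}
$$

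The values $\beta=1,2,4$ give the invariant matrix ensembles. We make the assumptions of Ref. [1].

* The potential $V$ is real analytic. For large $x$, both $V(x)$ and $V(-x)$ satisfy $V'(x)\ge c>0$ and $\sup_{x_0\le y\le x}V'(y)/y\le CV(x)$.
* The limiting density is $\varrho(\lambda)=\pi^{-1}r_V(\lambda)\sqrt{(\lambda-E_-)(E_+-\lambda)}$, with $r_V>0$ on $[E_-,E_+]$.
* The function $V(\lambda)/2-\int\log|\lambda-t|\varrho(t)dt$ attains its minimum only on $[E_-,E_+]$.

We treat the lower edge. The upper edge follows by reflection.

Kanzieper and Freilikher [2] derived the Airy kernel of the Gaussian unitary ensemble [3] for the quartic and sextic potentials, and suggested that it is universal. This has since been proved in great generality, first for $\beta=1,2,4$ [4] and then for all $\beta$ [5–7]. Loop equations give a recent alternative route [8]. The limit is the spectrum $\Lambda_1<\Lambda_2<\cdots$ of the stochastic Airy operator $-\partial_x^2+x+2\beta^{-1/2}b'(x)$ on the half-line, where $b'$ is white noise. For $V=\lambda^2/2$ and fixed $k$, Ramírez, Rider and Virág [9] proved that

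$$
\big(N^{2/3}(\lambda_i+2)\big)_{i\le k}\ \Rightarrow\ (\Lambda_i)_{i\le k}. \tag{2}
$$

These theorems concern a few eigenvalues or smooth observables. Bourgade, Erdős and Yau [6] allow a fixed number of eigenvalues with labels up to $N^{2/5-\epsilon}$, and note that $2/5$ is where the classical locations for two potentials separate. Bekerman, Figalli and Guionnet [7] compare two ensembles of equal size in total variation. Their map depends on the whole spectrum, and their edge statement is for Lipschitz observables. Convergence in total variation is known for a fixed number of Gaussian eigenvalues, and for a fixed label in other ensembles [10]. Quantitative comparisons of counting functions are known for the classical unitary ensembles [11].

Here we ask how many eigenvalues can be examined, by an arbitrary test, before the ensemble can be told apart from the Airy process. Define the Langer variable $f$ by

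$$
\tfrac23f(\lambda)^{3/2}=\pi\int_{E_-}^\lambda\varrho(t)\,dt. \tag{3}
$$

It is analytic near $E_-$, with $f'(E_-)>0$. Away from $E_-$ we extend it in any way to a smooth increasing diffeomorphism of $\mathbb R$. Put

$$
X_i=N^{2/3}f(\lambda_i),\qquad Z_i=N^{2/3}f'(E_-)(\lambda_i-E_-),\qquad \kappa=-\frac{f''(E_-)}{2f'(E_-)^2}.
$$

Write $X_{\le k}=(X_1,\dots,X_k)$. Let $d_{TV}$ be the largest difference between the probabilities that two laws give to a Borel set.

**Theorem 1.** *Let $\beta>0$ and $1\le k=k_N\le N$. Then $d_{TV}(X_{\le k},\Lambda_{\le k})\to0$ if and only if $k=o(N)$.*

Thus for $k=o(N)$ there is a coupling in which, with probability tending to one, $X_i=\Lambda_i$ exactly for all $i\le k$.

**Theorem 2.** *If $k/N^{2/5}\to\theta\in[0,\infty)$, then*

$$
d_{TV}(Z_{\le k},\Lambda_{\le k})\longrightarrow\operatorname{erf}\Big(\frac{3\sqrt{10\beta}}{64}\,|\kappa|\,\Big(\frac{3\pi\theta}2\Big)^{5/3}\Big). \tag{4}
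$$

*If $\kappa\ne0$ and $k/N^{2/5}\to\infty$, the distance tends to $1$.*

To my knowledge both results are new even for the Gaussian ensembles.

The proof takes two independent ensembles, of different sizes and potentials, and exchanges their first $K\gg k$ eigenvalues. After the field of the remaining eigenvalues has been screened, the exchange changes the density by a bounded factor. A martingale argument over several values of $K$ turns this bounded cost into a vanishing distance.

The main input is the optimal local law of Bourgade, Mody and Pain [1]. Conditioning on the outer eigenvalues comes from Ref. [6], and changes of variables from Refs. [7,12,13]. Assiotis [14] compares conditional log-gases in the bulk so that partition functions cancel. Exchanges between two copies are familiar from random surfaces [15].

## II. Rigidity near the edge

Call $\varphi\in C^2(\mathbb R)$ *adapted* to an interval $I$ if it is supported in $I$ and $|\varphi^{(m)}|\le|I|^{-m}$ for $m=0,1,2$. For a signed measure $\sigma$, let $\|\sigma\|_I$ be the supremum of $|\int\varphi\,d\sigma|$ over adapted $\varphi$. This quantity is invariant under affine changes of variable, and $\|\sigma\|_I\le(|J|/|I|)^2\|\sigma\|_J$ for $I\subset J$. A measure of total mass zero is called *neutral*. Constants in $\lesssim$ depend only on $V$ and $\beta$ unless indicated.

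Let $\sigma=\sum_i\delta_{\lambda_i}-N\varrho\,d\lambda$ and $S(z)=\int(\lambda-z)^{-1}d\sigma(\lambda)$. Theorem 1.1 of Ref. [1] gives $\eta_0>0$ such that, for every $q\ge1$,

$$
\|S(E+i\eta)\|_{L^q}\le C_q/\eta\qquad\text{if }0<\eta\le\eta_0,\quad E_--\eta\le E\le E_++\eta. \tag{5}
$$

The same paper proves that, for $0\le s\le N^{2/3}$,

$$
\mathbb P\big(\text{some }\lambda_i\notin[E_--sN^{-2/3},E_++sN^{-2/3}]\big)\le Ce^{-cs^{3/4}}. \tag{6}
$$

**Lemma 1.** *For every $q$, $\mathbb E\|\sigma\|_I^q\le C_q$ uniformly in $N$ and $I$. The number $n_{\rm out}$ of eigenvalues outside $[E_-,E_+]$ has bounded moments.*

*Proof.* Let $\eta=sN^{-2/3}\le\eta_0$. The number of eigenvalues in $[E_--\eta,E_-]$ is at most $2\eta|S(E_-+i\eta)|+Cs^{3/2}$, and likewise at $E_+$. Summing over dyadic $s$ and using (5) and (6) bounds the moments of $n_{\rm out}$.

Move each outlier to the nearest endpoint and call the new transform $S_*$. Then $|S-S_*|\le2n_{\rm out}/|\operatorname{Im}z|$. Consider the exterior of the region in (5) and of its mirror image, including $\infty$. There $(z-E_-)(z-E_+)S_*(z)$ is analytic and bounded, by neutrality. Its boundary values are bounded in $L^q$, by (5). Averaging against harmonic measure gives the same bound inside. Hence $\|S(z)\|_{L^q}\le C_q/|\operatorname{Im}z|$ for all nonreal $z$.

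Finally, use the Helffer–Sjöstrand formula with the extension $(\varphi(x)+iy\varphi'(x))\chi(y/|I|)$, where $\chi$ is a smooth cutoff. It gives $\|\sigma\|_I\lesssim|I|^{-2}\int_I\int_0^{|I|}y\,|S(x+iy)|\,dy\,dx$, and the claim follows. ∎

From now on $K\to\infty$ and $K=o(N)$. Set

$$
\gamma_K=(3\pi K/2)^{2/3},\qquad\delta_K=\gamma_KN^{-2/3},\qquad x_i=Z_i/\gamma_K .
$$

We keep the name $\sigma=\sum_i\delta_{x_i}-\rho$ in the variable $x$. We have $x_i=e(X_i/\gamma_K)$, where

$$
e(\xi)=\delta_K^{-1}f'(E_-)\big(f^{-1}(\delta_K\xi)-E_-\big)=\xi+\kappa\delta_K\xi^2+O(\delta_K^2)
$$

in every $C^m$ norm on compact sets. By (6) and Lemma 1, $x_1\to0$ in probability, and $x_j/(j/K)^{2/3}\to1$ in probability whenever $j\to\infty$ and $j=o(N)$.

The usual splitting of the energy [16] turns (1) into

$$
p\propto\exp\Big\{\frac\beta2\mathcal E(\sigma)-\beta\sum_i\zeta(x_i)\Big\},\qquad\mathcal E(\sigma)=\iint_{x\ne x'}\log|x-x'|\,d\sigma\,d\sigma . \tag{7}
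$$

The effective potential $\zeta$ vanishes on the support of $\rho$. To the left of $E_-$, its derivative in $\lambda$ is $-Nr_V\sqrt{(E_--\lambda)(E_+-\lambda)}$. Together with (3) this gives, for bounded $t\ge0$,

$$
\rho([0,e(t)])=Kt^{3/2},\qquad\zeta(e(-t))=\pi Kt^{3/2}. \tag{8}
$$

Let $F$ be smooth with $F'>0$, and let $\tau$ consist of unit atoms $\xi_i$ and a density. Then

$$
\mathcal E(F_*\tau)=\mathcal E(\tau)+\iint A_F\,d\tau\,d\tau-\sum_i\log F'(\xi_i),\qquad A_F(\xi,\eta)=\log\frac{F(\xi)-F(\eta)}{\xi-\eta}. \tag{9}
$$

Write $a=x_{K+1}$ and $\omega(\ell)=\min\{(K\ell)^{1/8},\ell^{-1/8}\}$. A configuration is *$M$-good* if

* (G1) $x_1\ge-\frac12$, and $\|\sigma\|_{[-L,L]}\le ML^{1/8}$ for $L=1,2,4,\dots$;
* (G2) $\|\sigma\|_{[a-\ell,a+\ell]}\le M\omega(\ell)$ for $1/K\le\ell\le4$;
* (G3) $a-x_K\ge1/(MK)$.

For fixed $M$, (G1) implies $a\to1$ as $K\to\infty$.

**Lemma 2.** *Take two ensembles, and let $K_0\to\infty$ be of smaller order than both sizes. There is $K\in[K_0,2K_0]$ such that each ensemble fails to be $M$-good with probability at most $\epsilon(M)+o(1)$. Here $\epsilon(M)\to0$ as $M\to\infty$, and $\epsilon$ does not depend on the sequence $K_0$.*

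*Proof.* Condition (G1) follows from (6), Lemma 1 and a union bound.

For the bound $M\ell^{-1/8}$ in (G2), choose for each dyadic $\ell$ a family of $O(1/\ell)$ intervals of length $4\ell$ that contains every possible $[a-\ell,a+\ell]$. Lemma 1 with $q=16$ bounds the failure probability by $CM^{-16}\sum_\ell\ell$.

The bound $M(K\ell)^{1/8}$ requires the choice of $K$. In the coordinate belonging to $K_0$, tile $[\frac12,2]$ by cells $I$ of length $1/K_0$. Let $I_j$ be the concentric interval of length $2^{j+2}/K_0$, and put $Y_I=\sup_{j\ge0}2^{-j/8}\|\sigma\|_{I_j}$. Then $\mathbb EY_I^2\lesssim1$, and $I$ holds at most $C(1+Y_I)$ eigenvalues. Therefore

$$
\sum_{K=K_0}^{2K_0}\sum_I\mathbb E\big[Y_I;\,x_{K+1}\in I\big]\lesssim\sum_I\mathbb E\big[(1+Y_I)Y_I\big]\lesssim K_0 .
$$

For some $K$ the inner sum is $O(1)$ in both ensembles. Markov's inequality gives (G2) for this $K$.

For (G3), assume (G1) and (G2), and suppose $x_K\in J=(a-1/K,a)$. At most $n_0=C(M)$ eigenvalues lie within $4/K$ of $a$. The points $t\in J$ at distance at least $1/(8n_0K)$ from all $x_j$, $j\ne K$, form a set of length at least $3/(4K)$.

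Moving $x_K$ to such a $t$ lowers the density by at most a factor $C(M)$. Indeed, each of the at most $n_0$ nearby distances shrinks by a bounded factor. The potential of the nearby part of $\rho$ has bounded oscillation on $J$. The potential of the rest of $\sigma$, smoothly cut off, has derivative $\lesssim M\sum_\ell\omega(\ell)/\ell+M\lesssim MK$ on $J$, where the sum is dyadic.

Average over $t$, and integrate over $x_K\in(a-\delta/K,a)$ and over the other eigenvalues. Each new configuration arises in at most $n_0+1$ ways. Thus $\mathbb P(\text{G1},\text{G2},\,a-x_K<\delta/K)\le C(M)\delta$. Enlarging $M$ finishes the proof. ∎

## III. Screening of the outer eigenvalues

Let $y=(x_{K+1},\dots,x_N)$. We now choose coordinates in which the conditional law of the first $K$ eigenvalues hardly depends on $y$, $V$ or $N$. For $\xi<1$ put

$$
d_\xi=1-\xi+1/K,\qquad g(d)=d^{1/4}+(Kd)^{-1/4}.
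$$

Call $u$ *tame with constant $C$* if $|u^{(m)}(\xi)|\le Cg(d_\xi)(1-\xi)^{-m}$ on $[-2,1)$ for $m=1,2$.

**Proposition 3.** *Fix $M$ and let $K$ be large. There is a Borel set $\mathcal Y$ that contains the outer part $y$ of every $M$-good configuration. For each $y\in\mathcal Y$ there is an increasing diffeomorphism $F_y:(-\infty,1)\to(-\infty,a)$, equal to $e$ on $(-\infty,\frac12]$, with the following properties. Put*

$$
\xi_i=F_y^{-1}(x_i)\quad(i\le K),\qquad\tau=\sum_{i\le K}\delta_{\xi_i}-\tfrac32K\sqrt\xi\,\mathbf 1_{[0,1]}\,d\xi .
$$

*(a) On $\{\xi_1\ge-1\}$ the joint density of $(y,\xi)$ is $c(y)\,p_0(\xi)\,e^{W_y(\tau)}$, where*

$$
p_0(\xi)=\exp\Big\{\frac\beta2\mathcal E(\tau)-\beta\pi K\sum_{\xi_i<0}|\xi_i|^{3/2}\Big\},\qquad W_y(\tau)=\int u_y\,d\tau+\iint B_y\,d\tau\,d\tau .
$$

*(b) The function $u_y$ is tame with constant $C(M)$. The kernel $B_y$ is symmetric, and on $[-2,1)^2$,*

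$$
|\partial_\xi^m\partial_\eta^nB_y|\le C(M)\,g(d_\xi)g(d_\eta)\,d_\xi^{-m}d_\eta^{-n},\qquad m,n\in\{1,2\}. \tag{10}
$$

*(c) If $y\in\mathcal Y$ and the configuration is $M'$-good, then $|\int u\,d\tau|\le C(M,M')$ for every $u$ that is tame with constant $1$.*

The factor $p_0$ is the same for all ensembles.

*Proof.* In Steps 1–4, $y$ comes from an $M$-good configuration. Everything constructed depends on $y$ alone.

*Step 1: the screening charge.* Let $r=R/K$, where $R=R(M)\ge1$ is fixed in Step 3. Put $a'=a+r$. A unit charge at $a'+T$, swept onto $(-\infty,a')$, has at $a'-D$ the density

$$
P(D,T)=\frac1\pi\frac{\sqrt{T/D}}{T+D}.
$$

It has mass one, and on $(-\infty,a']$ it has the same logarithmic potential as the point charge. After the substitution $D=s^2$, this is the Poisson formula for the half-plane.

Take a smooth partition $\chi_1+\chi_2+\chi_3=1$. Here $\chi_1$ falls from $1$ to $0$ on $[a+2r,a+4r]$, and $\chi_3$ rises from $0$ to $1$ on $[2,3]$. Let $\sigma_+=\sigma\mathbf 1_{[a,\infty)}$, and define

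$$
\nu=\chi_2\sigma+q_1\delta_{a+2r},\qquad b(x)=\int P(a'-x,t-a')\,d\nu(t)\quad(x<a'),
$$

$$
\Sigma_1=\chi_1\sigma_+-q_1\delta_{a+2r}+b\,\mathbf 1_{[a,a')} .
$$

Choose $q_1$ so that $\Sigma_1$ is neutral. A charge at $a'+T$ puts the fraction $\frac2\pi\arctan\sqrt{r/T}$ of its mass on $[a,a')$, and this equals $\frac12$ for $T=r$. The condition is therefore

$$
\frac{q_1}2=\int\chi_1\,d\sigma_++\int\frac2\pi\arctan\sqrt{\frac r{t-a'}}\;\chi_2(t)\,d\sigma(t).
$$

Decompose dyadically in the distance from $a$. Use (G2) on each piece, and the number of eigenvalues on the last piece, of length $1/K$. This gives $|q_1|\lesssim MR^{1/8}=M\omega(r)$.

Next, $P\le D^{-1}\min\{\sqrt{T/D},\sqrt{D/T}\}$, and each derivative costs a factor $D^{-1}$ or $T^{-1}$. Another dyadic decomposition gives, with $D=a'-x$ and $m\le5$,

$$
|b^{(m)}(x)|\lesssim M\omega(D)D^{-1-m}\quad(r\le D\le4),\qquad|b^{(m)}(x)|\lesssim MD^{-3/2-m}\quad(D\ge\tfrac18). \tag{11}
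$$

The constants do not depend on $R$. For $D<r$ we have $|b|\lesssim M\omega(r)(rD)^{-1/2}$, so $\Sigma_1$ has total variation at most $C(M,R)$.

Let $\chi_0$ rise from $0$ to $1$ on $[\frac58,\frac34]$, and let $\varphi_0$ be a smooth probability density supported there. Put

$$
\Sigma_2=(1-\chi_0)b-q_2\varphi_0,\qquad\tilde b=\chi_0b\,\mathbf 1_{(-\infty,a)}+q_2\varphi_0,
$$

and choose $q_2$ so that $\Sigma_2+\chi_3\sigma$ is neutral. Since $\int\chi_3\,d\sigma=-\int(1-\chi_3)\,d\sigma=O(M)$ by (G1), we have $|q_2|\lesssim M$. Hence $\tilde b$ obeys the first bound in (11), and it is supported in $[\frac58,a]$.

By construction,

$$
\sigma_+-\tilde b=(\nu-b)+\Sigma_1+\Sigma_2+\chi_3\sigma . \tag{12}
$$

The right side is neutral. Thus $\rho_y=\rho\mathbf 1_{(-\infty,a)}-\tilde b$ has mass exactly $K$.

*Step 2: the residual field.* Let $U$ be the logarithmic potential of (12) on $[-3,a)$. The term $\nu-b$ contributes nothing. The potentials of $\Sigma_2$ and $\chi_3\sigma$ have first and second derivatives $O(M)$, by (11) and (G1). The measure $\Sigma_1$ is neutral and supported in $[a,a+4r]$. Therefore

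$$
|U^{(m)}(x)|\le C(M,R)\Big[1+\frac{(a-x)^{-m}}{1+K(a-x)}\Big],\qquad m=1,2. \tag{13}
$$

*Step 3: the coordinates.* Define $G(t)=t$ for $t\le\frac12$, and

$$
G(t)=\Big(t^{3/2}-\frac1K\int_{-\infty}^{e(t)}\tilde b\Big)^{2/3},\qquad\tfrac12\le t<e^{-1}(a).
$$

The integral is $O(MK^{1/8})$. With $D=a'-e(t)\ge R/K$, the bound (11) gives

$$
|(G-\mathrm{id})^{(m)}(t)|\lesssim M(KD)^{-7/8}D^{1-m},\qquad1\le m\le5,
$$

provided $MR^{-7/8}$ is small. Fix $R=R(M)$ so large that $|G'-1|\le\frac14$. Then $G$ maps $(-\infty,e^{-1}(a))$ onto $(-\infty,1)$. Its inverse $F_0=\mathrm{id}+v$ satisfies

$$
|v'|\le\tfrac12,\qquad|v^{(m)}(\xi)|\le C(M)(Kd_\xi)^{-7/8}d_\xi^{1-m},\quad1\le m\le5. \tag{14}
$$

Set $F=F_y=e\circ F_0$. By (8), $F$ carries $\frac32K\sqrt\xi\,\mathbf 1_{[0,1]}d\xi$ to $\rho_y$. Consequently

$$
F_*\tau=\sigma\mathbf 1_{(-\infty,a)}+\tilde b,\qquad\sigma=F_*\tau+(\sigma_+-\tilde b). \tag{15}
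$$

Insert (15) into (7), use (8) and (9), and include the Jacobian $\prod_iF'(\xi_i)$. This proves (a), with

$$
u_y=\beta\,U\circ F+\Big(1-\frac\beta2\Big)\log F',\qquad B_y=\frac\beta2A_F .
$$

*Step 4: proof of (b).* Tameness of $u_y$ follows from (13), (14) and $a-F(\xi)\asymp1-\xi$.

For the kernel, write $A_F=A_e(F_0(\xi),F_0(\eta))+\log(1+Q)$, where $Q=(v(\xi)-v(\eta))/(\xi-\eta)$. The first term has mixed derivatives at most $C(M)d_\xi^{1-m}d_\eta^{1-n}$, which satisfies (10). With $d_*=\max(d_\xi,d_\eta)$, we claim that

$$
|\partial_\xi^m\partial_\eta^nQ|\le C(M)(Kd_*)^{-7/8}d_\xi^{-m}d_\eta^{-n},\qquad0\le m,n\le2 .
$$

If $d_\xi/d_\eta\in[\frac12,2]$, differentiate $Q=\int_0^1v'(\eta+s(\xi-\eta))\,ds$ and use (14). Otherwise $|\xi-\eta|\asymp d_*$ and $|v(\xi)-v(\eta)|\le C(M)K^{-7/8}d_*^{1/8}$, and the claim follows from the Leibniz rule and (14).

Since $|Q|\le\frac12$, the same bound holds for $\log(1+Q)$. It implies (10), because $(Kd_*)^{-7/8}\le g(d_\xi)g(d_\eta)$.

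We define $\mathcal Y$ as the set of $y$ with $|a-1|\le\frac18$ for which the bounds just obtained on $\tilde b$, $U$ and $v$ hold.

*Step 5: proof of (c).* Since $\tau$ is neutral, we may subtract from $u$ its value at $1-K^{-1/2}$. Integration then gives $|u|\lesssim g(d_\xi)$ for $1-\xi\ge1/K$, and $|u|\lesssim1+\log\frac1{K(1-\xi)}$ for $1-\xi<1/K$.

Split $u$ by a smooth partition of unity on $[-1,1)$. Take one piece for each dyadic scale $1-\xi\asymp\ell\ge1/K$, and a last piece where $1-\xi\le2/K$.

After composition with $F^{-1}$, the piece of scale $\ell$ is at most $C(M)g(\ell)$ times a function adapted to $[a-C\ell,a+C\ell]$, and it is supported to the left of $a$. By (15), (G1), (G2) and the bound on $\tilde b$, it contributes at most $C(M,M')g(\ell)\omega(\ell)$. The sum over scales converges:

$$
\sum_\ell g(\ell)\omega(\ell)\le\sum_\ell\big(\ell^{1/8}+(K\ell)^{-1/8}\big)\lesssim1 .
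$$

The last piece meets at most $C(M')$ atoms, and by (G3) all of them are at distance $\gtrsim1/(M'K)$ from $1$. The density of $\tau$ there is $O(K)$. So this piece is bounded as well. ∎

## IV. Exchange of the inner eigenvalues

**Proposition 4.** *Take two ensembles with the same $\beta$, potentials $V,V'$ and sizes $N,N'\to\infty$. If $k=o(\min(N,N'))$, then $d_{TV}(X_{\le k},X'_{\le k})\to0$.*

*Proof.* Let the ensembles be independent. Fix Borel sets $E=E_N\subset\mathbb R^k$, and put

$$
\mathcal D=\mathbf 1_E(X_{\le k})-\mathbf 1_E(X'_{\le k}).
$$

We must show that $\mathbb E\mathcal D\to0$. Fix $M$ and an integer $J$. By Lemma 2 we can choose

$$
k\ll K_0\ll K_1\ll\dots\ll K_J\ll\min(N,N')
$$

so that its conclusion holds at every $K_j$. Let $\mathcal F_j$ be generated by the eigenvalues of both ensembles with labels above $K_j$, and let $\mathcal D_j=\mathbb E[\mathcal D\mid\mathcal F_j]$. This is a reverse martingale bounded by $1$. Hence for some $j\in\{1,\dots,J\}$,

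$$
\|\mathcal D_j-\mathcal D_{j-1}\|_{L^2}\le J^{-1/2}. \tag{16}
$$

Apply Proposition 3 to both ensembles with $K=K_j$, and write $K'=K_{j-1}$.

*The exchange.* Let $\Omega$ be the event that $y\in\mathcal Y$, $y'\in\mathcal Y'$, and $\xi_i,\xi_i'\in[-1,\frac12]$ for all $i\le k$. The involution

$$
(y,\xi;y',\xi')\mapsto(y,\xi';y',\xi)
$$

preserves $\Omega$. The factors $c(y)$, $c'(y')$ and $p_0$ cancel, so it multiplies the density by $e^\Delta$, where

$$
\Delta=W_y(\tau')+W'_{y'}(\tau)-W_y(\tau)-W'_{y'}(\tau').
$$

Put $w=\mathbf 1_\Omega\min(1,e^\Delta)$. The measure $w\,d\mathbb P$ is invariant under the exchange. On $\Omega$ we have $X_i=\gamma_K\xi_i$ and $X'_i=\gamma_K\xi'_i$ for $i\le k$. So $\mathcal D$ changes sign under the exchange, while $\mathcal D_j$ is unchanged. Therefore

$$
\mathbb E[w\,\mathcal D_j\,\mathcal D]=0. \tag{17}
$$

*The weight is not small.* Suppose both configurations are $M$-good. Apply Proposition 3(c) to $\eta\mapsto\partial_\xi^mB_y(\xi,\eta)$. By (10), the function $\xi\mapsto\int B_y(\xi,\eta)\,d\tau(\eta)$ is tame. A second application of (c) bounds $W_y(\tau)$. The other three terms of $\Delta$ are bounded in the same way. Thus, for some $c=c(M)>0$,

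$$
\mathbb P(w<c)\le2\epsilon(M)+o(1). \tag{18}
$$

*The weight ignores the first $K'$ eigenvalues.* Let $L=2(K'/K)^{2/3}\to0$. Take a smooth cutoff $\chi$ equal to $1$ on $[-L,L]$ and supported in $[-2L,2L]$, and put

$$
\tau_0=\chi\tau-\Big(\int\chi\,d\tau\Big)\delta_0 .
$$

With probability tending to one, $x_1,\dots,x_{K'}\in e([-L,L])$. In that case $\tau-\tau_0$ equals the $\mathcal F_{j-1}$-measurable measure $\tilde\tau$ obtained from the same formula with $\xi_1=\dots=\xi_{K'}=0$. For $\varphi\in C^2$,

$$
\Big|\int\varphi\,d\tau_0\Big|=\Big|\int\chi\,(\varphi-\varphi(0))\,d\tau\Big|\lesssim L\,\|\sigma\|_{[-3L,3L]}\sup_{[-1,1/2]}\big(|\varphi'|+|\varphi''|\big).
$$

Also,

$$
W_y(\tau)-W_y(\tau-\tau_0)=\int\Big(u_y+2\int B_y\,d\tau\Big)d\tau_0-\iint B_y\,d\tau_0\,d\tau_0 .
$$

On $M'$-good configurations, the function in parentheses has first and second derivatives bounded by $C(M,M')$ on $[-1,\frac12]$. The mixed derivatives of $B_y$ are bounded there too. By Lemma 1, and since $M'$ is arbitrary, the difference tends to zero in probability on $\{y\in\mathcal Y,y'\in\mathcal Y'\}$. The same holds for the other three terms of $\Delta$.

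Let $\tilde\Delta$ be $\Delta$ evaluated at $\tilde\tau,\tilde\tau'$, and let $\tilde w=\mathbf 1_{\{y\in\mathcal Y,y'\in\mathcal Y'\}}\min(1,e^{\tilde\Delta})$. Then $\tilde w$ is $\mathcal F_{j-1}$-measurable and $\mathbb E|w-\tilde w|\to0$.

*Conclusion.* We have $\mathbb E[\tilde w\,\mathcal D_j(\mathcal D_{j-1}-\mathcal D)]=0$. By (16) and (17),

$$
\mathbb E[w\mathcal D_j^2]=\mathbb E[w\mathcal D_j(\mathcal D_j-\mathcal D_{j-1})]+\mathbb E[w\mathcal D_j(\mathcal D_{j-1}-\mathcal D)]\le J^{-1/2}+o(1).
$$

With (18) this gives

$$
(\mathbb E\mathcal D)^2\le\mathbb E\mathcal D_j^2\le2\epsilon(M)+\frac1{c(M)\sqrt J}+o(1).
$$

Let $N,N'\to\infty$, then $J\to\infty$, and then $M\to\infty$. ∎

*Proof of sufficiency in Theorem 1.* Let $V'=\lambda^2/2$, for which $f'(E_-)=1$. For fixed $k$, (2) gives $X'_{\le k}\Rightarrow\Lambda_{\le k}$ as $N'\to\infty$. Total variation is lower semicontinuous under weak convergence. So for each $N$ there is $N'\ge N$ with

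$$
d_{TV}(X_{\le k},\Lambda_{\le k})\le d_{TV}(X_{\le k},X'_{\le k})+1/N .
$$

The right side tends to zero by Proposition 4. ∎

## V. A finite fraction of the spectrum

For functions on $\mathbb R$, define

$$
[u]^2=\iint\Big(\frac{u(t)-u(s)}{t-s}\Big)^2dt\,ds,\qquad\mathcal V(\varphi)=\frac{[\,t\mapsto\varphi(t^2)\,]^2}{4\beta\pi^2}.
$$

The quantity $[u]^2$ is $2\pi$ times the Dirichlet energy of the harmonic extension of $u$ to the half-plane. It is invariant under dilations.

We use the global central limit theorem [13]. For smooth compactly supported $\varphi(\lambda)$, the statistic $\int\varphi\,d\sigma$ has a Gaussian limit with variance $(2\beta)^{-1}\sum_nn\varphi_n^2$. Here $\varphi_n$ are the Chebyshev coefficients of $\varphi$ on $[E_-,E_+]$. By conformal invariance of the Dirichlet energy, this variance equals $\mathcal V(\varphi\circ\mathsf w^{-1})$, where $\mathsf w(\lambda)=(\lambda-E_-)/(E_+-\lambda)$.

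**Lemma 5.** *Each of the following families is tight, and all its limit points are Gaussian with variance $\mathcal V(\varphi)$.*

*(i) $S_L=\sum_i\varphi(\Lambda_i/L)-\pi^{-1}\int_0^\infty\varphi(x/L)\sqrt x\,dx$ as $L\to\infty$, for $\varphi\in C_c^\infty$.*

*(ii) $\int\varphi(x)\,d\sigma(x)$ as $K\to\infty$ with $K=o(N)$, for $\varphi\in C^2$ with $|\varphi^{(m)}|\lesssim(1+|x|)^{-1-m}$, $m\le2$.*

*Proof.* (i) Fix a small $\delta>0$ and take $N=\lfloor(L/\delta)^{3/2}\rfloor$. With probability tending to one, the analogue of $S_L$ for the $X_i$ involves only the first $C_\varphi\delta^{3/2}N$ eigenvalues. By the sufficiency just proved, its law is within $\eta(\delta)+o(1)$ of the law of $S_L$, where $\eta(\delta)\to0$ as $\delta\to0$.

By Lemma 1 and the global theorem, this analogue converges to a Gaussian variable whose mean is bounded uniformly in $\delta$. Its variance is $\mathcal V(\varphi(\delta^{-1}f\circ\mathsf w^{-1}))$. By dilation invariance, this tends to $\mathcal V(\varphi)$ as $\delta\to0$. This proves (i).

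(ii) For $\varphi\in C_c^\infty$, combine (i) with the sufficiency in Theorem 1, Lemma 1, and $\varphi\circ e\to\varphi$ in $C^2$. For general $\varphi$, approximate in the norm

$$
\|\varphi\|_{C^2[-1,1]}+\sum_{L=1,2,4,\dots}\ \max_{m\le2}\ L^m\sup_{L\le|x|\le2L}|\varphi^{(m)}(x)| .
$$

This norm controls $\mathcal V^{1/2}$, and by Lemma 1 it controls the $L^2$ norm of the statistic. ∎

*Proof of necessity in Theorem 1.* Suppose that the distance tends to zero along a subsequence on which $k\ge\theta N$, with $\theta>0$. For small $\delta$ and $\varphi\in C_c^\infty(0,\delta)$, the sum $\sum_i\varphi(f(\lambda_i))$ then involves only the first $k$ eigenvalues, with probability tending to one. Compare the global theorem with Lemma 5(i) at $L=N^{2/3}$. This gives

$$
\mathcal V(\varphi\circ\psi^{-1})=\mathcal V(\varphi),\qquad\psi=\mathsf w\circ f^{-1}.
$$

For $\varphi_1,\varphi_2$ with disjoint supports, the bilinear form of $\mathcal V$ is

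$$
-\frac1{\beta\pi^2}\iint\varphi_1(x)\varphi_2(x')\,\partial_x\partial_{x'}\Gamma(x,x')\,dx\,dx',\qquad\Gamma(x,x')=\log\Big|\frac{\sqrt x-\sqrt{x'}}{\sqrt x+\sqrt{x'}}\Big| .
$$

The function $\Gamma(\psi(x),\psi(x'))-\Gamma(x,x')$ is smooth on $(0,\delta)^2$, and by polarization its mixed derivative vanishes. It is symmetric and tends to zero as $x'\to0$, so it vanishes identically. Hence $\psi(x)/\psi(x')=x/x'$.

It follows that $f$ is a multiple of $\mathsf w$ near $E_-$. By analyticity, the function defined in (3) is then a multiple of $\mathsf w$ on all of $(E_-,E_+)$. But that function is bounded, while $\mathsf w$ is not. This contradiction completes the proof. ∎

## VI. Linear scaling

We prove Theorem 2. The distance is nondecreasing in $k$, so it suffices to treat $0<\theta<\infty$. By Theorem 1, we may replace $\Lambda_{\le k}$ by $X_{\le k}$. Take $K=k$. We must compare the laws of $(x_i)_{i\le k}$ and $(e^{-1}(x_i))_{i\le k}$, and

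$$
k\,(e(x)-x)\to\alpha x^2,\qquad\alpha=\kappa\,(3\pi/2)^{2/3}\theta^{5/3}.
$$

Both bounds come from one extremal function. In Chebyshev polynomials, $t^5=\sum_nc_nT_n(t)$ with $(c_1,c_3,c_5)=(10,5,1)/16$, so $\sum_nnc_n^2=45/64$. Let $h_*-iu_*$ be the boundary value from above of $\sum_nc_n(t+\sqrt{t^2-1})^{-n}$. Then:

* $h_*$ is odd and equals $t^5$ on $[-1,1]$;
* $u_*$ is even, vanishes outside $[-1,1]$, and $u_*(\cos\vartheta)=\sum_nc_n\sin n\vartheta$.

Computing the Dirichlet energy in the exterior of the unit disc, and integrating by parts, gives

$$
[h_*]^2=[u_*]^2=\frac{45\pi^2}{64},\qquad\Big|\int_{-1}^1u_*'(t)\,t^5dt\Big|=\frac\pi2\cdot\frac{45}{64}. \tag{19}
$$

Put

$$
s_*=\frac{3\pi|\alpha|}2\cdot\frac{\sqrt{45\beta}}{16}.
$$

The right side of (4) is $\operatorname{erf}(s_*/\sqrt8)$. This is the distance between two unit Gaussians whose means differ by $s_*$.

*Lower bound.* Let $\varphi\in C_c^\infty(-1,1)$ and $u(t)=\varphi(t^2)$. With probability tending to one, only the first $k$ eigenvalues enter the sums below. In probability,

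$$
\sum_i\varphi(x_i)-\sum_i\varphi(e^{-1}(x_i))\to\frac{3\alpha}2\int_0^1\varphi'(x)x^{5/2}dx=\frac{3\alpha}4\int_{-1}^1u'(t)t^5dt .
$$

By Lemma 5(ii), the lower limit of the distance is at least $\operatorname{erf}(s/\sqrt8)$, where $s$ is the modulus of this shift divided by $\sqrt{\mathcal V(\varphi)}$. Approximate $u_*$ by dilation and mollification. By (19), $s\to s_*$.

*Upper bound.* Let $h\in C_c^\infty$ be odd and equal to $-\frac32\alpha t^5$ near $[-1,1]$. Define $v$ on the positive axis by $h(t)=\frac32t\,v(t^2)$. Extend it to a function in $C_c^\infty$ that equals $-\alpha x^2$ near $[-1,1]$.

Choose $v_N\to v$ in $C^\infty$, with common compact support, so that $T=\mathrm{id}+v_N/k$ equals $e^{-1}$ on a fixed neighbourhood of $[-1,1]$. The distance we seek is at most

$$
\mathbb E(1-e^{\Delta_T})_++o(1),\qquad e^{\Delta_T}=\frac{p(Tx_1,\dots,Tx_N)\prod_iT'(x_i)}{p(x_1,\dots,x_N)} .
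$$

Let $\mu_N=(T^{-1})_*\rho-\rho$. This measure is neutral and compactly supported. Its density is $x^{3/2}$ times a smooth function that converges with all derivatives. Its limit $\mu$ has distribution function $h(\sqrt x)$. Let $U_N$ and $U_\infty$ be the logarithmic potentials of $\mu_N$ and $\mu$. By (7) and (9),

$$
\begin{aligned}
\Delta_T={}&-\beta\int U_N\,d\sigma+\frac\beta2\mathcal E(\mu_N)+\frac\beta2\iint A_T\,d(\sigma-\mu_N)\,d(\sigma-\mu_N)\\
&+\Big(1-\frac\beta2\Big)\sum_i\log T'(x_i)-\beta\sum_i\big(\zeta(Tx_i)-\zeta(x_i)\big).
\end{aligned}
$$

We estimate the terms in turn.

* The kernel $kA_T$ is uniformly smooth. It vanishes when both variables are large, and it decays like the inverse of either one, with correspondingly faster decay of its derivatives. By Lemma 1, the double integral is $O(1/k)$ in probability.
* The sum of $\log T'$ is a bounded constant plus $O(1/k)$ in probability.
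* The last sum is $O(n_{\rm out}|x_1|^{5/2})$, which tends to zero in probability.
* The densities of $\mu_N$ converge in $C^{1,1/2}$, so $U_N\to U_\infty$ in the norm used in Lemma 5(ii).

Hence $\Delta_T=c_N-\beta\int U_\infty\,d\sigma+o(1)$ in probability, with bounded constants $c_N$.

Now $U_\infty(t^2)=\int\log|t-s|\,h'(s)\,ds$ is $\pi$ times the Hilbert transform of $h$. The Hilbert transform preserves $[\,\cdot\,]$. By Lemma 5(ii), every limit point of $\Delta_T$ is Gaussian with variance

$$
s^2=\beta^2\mathcal V(U_\infty)=\frac\beta4[h]^2 .
$$

Under the tilted law $e^{\Delta_T}d\mathbb P$, the variable $\Delta_T$ is distributed as $-\Delta_{T^{-1}}$ is under $\mathbb P$. The latter is tight by the same expansion. So $e^{\Delta_T}$ is uniformly integrable, and the limiting mean must be $-s^2/2$, as in Le Cam's first lemma. Therefore $\mathbb E(1-e^{\Delta_T})_+\to\operatorname{erf}(s/\sqrt8)$.

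Finally, for $\epsilon>0$ the function $(1+\epsilon)^5h_*(t/(1+\epsilon))$ equals $t^5$ near $[-1,1]$. Smooth it outside that neighbourhood, cut it off at infinity, and multiply by $-\frac32\alpha$. This gives admissible functions $h$ with $[h]\to\frac32|\alpha|[h_*]$. By (19), $s\to s_*$. The two bounds agree, and Theorem 2 is proved. ∎

## VII. Quartic and sextic confinement potentials

Suppose $\varrho(E_-+t)=\varrho_0\sqrt t\,(1+\varrho_1t+\cdots)$. Then (3) gives $f'(E_-)=(\pi\varrho_0)^{2/3}$ and $\kappa=-\frac25\varrho_1(\pi\varrho_0)^{-2/3}$. The constant $\kappa$ is unchanged by a rescaling of $\lambda$. For monomial potentials with support scaled to $[-1,1]$ we obtain:

| Potential | $\varrho(\lambda)/\sqrt{1-\lambda^2}$ | $\kappa$ |
|---|---|---|
| quadratic | $2/\pi$ | $1/20$ |
| quartic | $\frac4{3\pi}(1+2\lambda^2)$ | $19/(30\cdot2^{5/3})$ |
| sextic | $\frac2{5\pi}(3+4\lambda^2+8\lambda^4)$ | $7/(6\cdot72^{1/3})$ |

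In the last two cases with $\beta=2$, $Z$ is, up to sign, the scaling variable in Eqs. (16) and (28) of Ref. [2]. Since $\kappa\neq0$, the Airy law found there holds in total variation exactly for $k=o(N^{2/5})$ eigenvalues. In the variable (3) it holds exactly for $k=o(N)$.

By Lemma 1, the number of scaled eigenvalues in a bounded set has bounded moments. So all correlation functions also converge, locally in $L^1$. For $\beta=2$ their limits are the determinants of the Airy kernel.

## VIII. Concluding remarks

Once the limiting density is unfolded, no test based on a vanishing fraction of the spectrum next to a regular soft edge can asymptotically distinguish the model from the Airy$_\beta$ process. Every statistic of these eigenvalues is therefore universal, including the smallest gap and the largest deviation from the classical locations. Any positive fraction of the spectrum reveals the difference through the variance of a linear statistic. Without unfolding, the correction to the square-root density becomes visible at $N^{2/5}$ eigenvalues, in the manner given by (4).

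The argument gives no rate of convergence. It is restricted to analytic one-cut potentials, for which the local law (5) is available, and it does not weaken the smoothness assumptions of Refs. [6,7].
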